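\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal{A}}
\newcommand\cH{\mathcal{H}}
\newcommand\cD{\mathcal{D}}
\newcommand\cI{\mathcal{I}}

\begin{document}

\title[The dimension threshold for bounded NLW]{The dimension threshold for wave equations with bounded smooth nonlinearity, and blowup for sine-Gordon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\Box u=f(u)$ for a field $u\colon\R^{1+d}\to\R^m$, where $f$ is smooth and is bounded together with each of its derivatives. Smooth solutions were known to be global for $d\le9$, and Tao constructed singular solutions for $d\ge11$ and $m\ge2$. We settle the remaining cases: global regularity holds for $d=10$, and it fails for $d\ge11$ already when $m=1$. Thus, for every $m$, global regularity holds for all such $f$ if and only if $d\le10$. We also prove that the sine-Gordon equation $\Box u=\sin u$ blows up in finite time in all sufficiently high dimensions.
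\end{abstract}

\maketitle

\section{Introduction}

Let $\Box:=-\partial_t^2+\Delta$, and consider the equation
\begin{equation}\label{nlw}
\Box u=f(u)
\end{equation}
for $u\colon\R^{1+d}\to\R^m$. We call $f\colon\R^m\to\R^m$ \emph{admissible} if it is smooth, $f(0)=0$, and $f$ and each of its derivatives is bounded. The basic example is $f=\sin$. Smooth compactly supported data generate a unique smooth solution on a maximal interval $[0,T_*)$, and if $T_*<\infty$ then this solution is unbounded \cite{sogge}. We say that \emph{global regularity} holds if $T_*=\infty$ for all such data.

For $d\le9$, global regularity goes back to Heinz, Pecher, Brenner and von Wahl; see \cite{bvw} and \cite[Appendix A]{tao}. Tao \cite{tao} showed that it fails for some admissible $f$ when $d\ge11$ and $m\ge2$. He left open the dimension $d=10$, the scalar case $m=1$, the case in which $f$ is a gradient, and the sine-Gordon equation. We know of no later progress on these questions. Blowup for real scalar defocusing equations was recently proved in \cite{cip,swz}, but there $f$ is a power, and the constructions rest on the scaling symmetry.

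Our main result answers the first three questions.

\begin{theorem}[The threshold dimension]\label{main}
Let $d,m\ge1$.
\begin{enumerate}[(i)]
\item If $d\le10$, global regularity holds for every admissible $f$.
\item If $d\ge11$, there is an admissible $f$, which is a gradient, for which global regularity fails.
\end{enumerate}
\end{theorem}

We also answer the fourth question in high dimensions.

\begin{theorem}[Blowup for sine-Gordon]\label{sg}
There is $d_0$ such that global regularity fails for $\Box u=\sin u$ in every dimension $d\ge d_0$.
\end{theorem}

By adding dummy variables and using finite speed of propagation, one sees that blowup in one dimension implies blowup in all higher ones. Extra components can also be added trivially. So in Theorem \ref{main} it suffices to treat $d=10$ in (i), and $d=11$, $m=1$ in (ii).

We now describe the proofs informally. They all start from the cascade found in \cite{tao}. Suppose that $u$ has frequency $K$ and gradient $N=K^\lambda$ on a cube of side $1/K$. Then $f(u)$ has frequency $N$ there, and it can emit a wave that focuses to a gradient of size $N^{\frac{d-1}2}K^{-\frac{d+1}2}$. This is at least $N^\lambda$ when
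\[
\lambda^2-\tfrac{d-1}2\lambda+\tfrac{d+1}2\le0 .
\]
For $d=11$ the solutions are $2\le\lambda\le3$, and for $d=10$ there are none.

In ten dimensions the Strichartz estimates do not detect this failure. We use an additional fact: the frequency $N$ part of $f(u)$ essentially lives on a union of cubes of side $1/K$, and a thin neighbourhood of a light cone meets only a small part of each cube. This leads to an estimate of amalgam type. The possible relevance of amalgam spaces \cite{tao-low} was suggested in \cite[Appendix A]{tao}.

For blowup, Tao chooses $u$ and reads off $f$ from the injectivity of $u$. This is not possible for scalars. Instead we use that $f(u)$ emits an incoming wave where $u$ is stationary along an incoming light ray. For Theorem \ref{main}(ii) we take $f$ to be a sum of bumps, tuned by a fixed point argument so that each wave is stationary to high order at the height of the next bump. For Theorem \ref{sg} there is nothing to tune. We select a scale at which the solution is most concentrated, in the spirit of the doubling arguments of \cite{pqs}, and show that it creates a more concentrated wave. The danger is cancellation between different stationary points. We exclude it by exploiting that, in high dimensions, the radial variable acts as the time variable of a heat equation.

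\begin{remark}
Our $d_0$ comes from a compactness argument and is not explicit. The behaviour of sine-Gordon for $11\le d<d_0$ remains open. Both blowup proofs are by contradiction, and do not describe the first singularity.
\end{remark}

\subsection{Notation}
We write $X\lesssim Y$ or $X=O(Y)$ for $|X|\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. The permitted dependence of constants is stated in each section; they may always depend on the number of derivatives taken. We put $\langle\xi\rangle:=1+|\xi|$.

\section{A lemma on spherically symmetric waves}

Let $d=2k+1$. For spherically symmetric functions we use the coordinates
\[
v:=t+r,\qquad w:=t-r,\qquad \rho:=v-w=2r,\qquad r=|x| .
\]
A \emph{ray} is a line on which $v$ is constant. The equation $\Box u=F$ reads
\begin{equation}\label{null}
u_{vw}-\frac k\rho(u_v-u_w)=-\frac F4 .
\end{equation}
The average of the plane waves $h(t+x\cdot\omega)$ over unit vectors $\omega$ is
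\[
\cA h(v,w):=\frac{(2k-1)!}{(k-1)!^2}\,\rho^{1-2k}\int_w^v(v-\tau)^{k-1}(\tau-w)^{k-1}h(\tau)\,d\tau .
\]
This is a free wave which equals $h$ on the axis $\rho=0$. With $c_k:=\frac{(k-1)!}{(2k-1)!}$, set
\[
\cH u:=c_k\rho^{1-k}\partial_v^k(\rho^{2k-1}u),\qquad
\cD F:=-\frac{c_k}4\rho^{-k}\partial_v^{k-1}(\rho^{2k}F).
\]
Note that $\cH\cA h=h(v)$. Part (i) below is a form of the Newman--Penrose conservation law \cite{np}.

\begin{lemma}\label{rad}
Let $u$ be a smooth spherically symmetric solution of $\Box u=F$ on a triangle $w_1\le w\le v\le v_1$.
\begin{enumerate}[(i)]
\item $\partial_w\cH u=\cD F$, and $\cH u=u$ on the axis.
\item We have
\begin{equation}\label{green}
u=\cA[\cH u(\cdot,w_1)]+\rho^{1-2k}\int_{w_1}^w\int_w^vG\,F(\tau,w')\,d\tau\,dw',
\end{equation}
where $G=G(v,w,\tau,w')$ is smooth for $\tau>w'$ and $|\partial_v^iG|\lesssim_k\rho^{k-1-i}(\tau-w')^k$.
\item If $|F|\le1$ and $h(t):=u(t,t)$, then $E:=u-\cA h$ obeys $|E_v|,|E_w|\le\rho/4$.
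\end{enumerate}
\end{lemma}

\begin{proof}
With $z:=\rho^{2k-1}u$, equation \eqref{null} becomes $\rho z_{vw}+(k-1)(z_v-z_w)=-\rho^{2k}F/4$. Applying $\partial_v^{k-1}$ turns the left side into $\rho^k\partial_w(\rho^{1-k}\partial_v^kz)$. This gives the first claim in (i), and the second follows from the product rule.

Taylor's formula for $z(\cdot,w)$ at $w$ says that $u(v,w)=\cA[\cH u(\cdot,w)](v,w)$. Insert
\begin{equation}\label{cons}
\cH u(\tau,w)=\cH u(\tau,w_1)+\int_{w_1}^w\cD F(\tau,w')\,dw'
\end{equation}
and integrate by parts $k-1$ times in $\tau$. There are no boundary terms, and we obtain \eqref{green} with $G$ a constant multiple of
\[
(\tau-w')^{2k}\partial_\tau^{k-1}\big[(v-\tau)^{k-1}(\tau-w)^{k-1}(\tau-w')^{-k}\big].
\]
The bound on $G$ follows from $\tau-w\le\tau-w'$.

In (iii), $E$ and its gradient vanish on the axis, so $\mu:=\sup\max(|E_v|,|E_w|)/\rho$ is finite. By \eqref{null},
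\[
\partial_w(\rho^kE_v)=-k\rho^{k-1}E_w-\rho^kF/4,\qquad
\partial_v(\rho^kE_w)=k\rho^{k-1}E_v-\rho^kF/4 .
\]
Integrating from the axis gives $(k+1)\mu\le k\mu+1/4$.
\end{proof}

\section{A free wave with a plateau}

In this section and the next, $d=11$ and $k=5$. For a function $W(v,w)$, let $JW\in\R^{10}$ consist of the Taylor coefficients of orders $0,\dots,8$ of $x\mapsto W(0,-x)$ at $x=1$, together with $W_v(0,-1)$.

\begin{proposition}\label{prof}
There are functions $g_\theta,\psi_\theta\in C_c^\infty(\R)$, depending affinely on $\theta\in\R^{10}$, with $g_\theta=0$ on $(-\infty,-2]$, and there is $\eps>0$, such that $g:=g_0$, $V:=\cA g$ and $\Phi(x):=V(0,-x)$ have the following properties.
\begin{enumerate}[(i)]
\item $\Phi>0$ on $[0,\infty)$. Near $x=1$ we have $\Phi(x)=1-(x-1)^8$, and $A:=V_v(0,-1)>0$. The only other solution of $\Phi=1$ is a point $x_0\in(0,1)$ with $\Phi'(x_0)<0$.
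\item $|V-2|\le1/4$ for $-\eps\le w\le v\le0$, and $\frac12x^{-5}\le V(v,-x)\le2x^{-5}$ for $-\eps\le v\le0$, $x\ge2$.
\item $J(\cA g_\theta-V)=\theta$.
\item For $\tau\le0$,
\[
-\frac{c_5A^4}4\int_\R\psi_\theta^{(4)}(A\tau-\xi^8)\,d\xi=g_\theta(\tau).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Given any smooth $\Phi$ on $[0,\infty)$, define $g(-x):=c_5x^{-4}\partial_x^5(x^9\Phi(x))$, which is smooth up to $x=0$, and extend it smoothly with compact support in the positive direction. Taylor's formula gives $\cA g(0,-x)=\Phi(x)$. By \eqref{null}, $V=\cA g$ obeys $\partial_w(\rho^5V_v)=-5\rho^4V_w$, and hence
\begin{equation}\label{slope}
V_v(0,-1)=-5\int_0^1x^4\Phi'(x)\,dx=20\int_0^1x^3\Phi(x)\,dx-5\Phi(1).
\end{equation}
Choose a positive $\Phi$ with the shape described in (i), equal to $2$ on $[0,1-\eta]$ and to $x^{-5}$ on $[2,\infty)$. For small $\eta$ we have $A>0$ by \eqref{slope}, and $g$ vanishes on $(-\infty,-2]$. The function $x^5V(v,-x)$ equals $1$ at $v=0$, and is Lipschitz in $v\in[-1,0]$ uniformly in $x\ge2$. Together with $V(0,0)=2$, this gives (ii).

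The $8$-jet of $\Phi$ at $1$ and the functional \eqref{slope} are linearly independent on $C_c^\infty((0,2))$. Perturbing $\Phi$ by a dual basis gives $g_\theta$ and (iii).

Let $I^\alpha$ be the Riemann--Liouville integral from $-\infty$. These operators form a semigroup on smooth functions that vanish near $-\infty$, and $\int_\R\psi(s-\xi^8)\,d\xi=\frac14\Gamma(\frac18)I^{1/8}\psi(s)$. So a constant multiple of $I^{31/8}[g_\theta(\cdot/A)]$ satisfies (iv). We obtain $\psi_\theta$ by cutting it off to the right of $1$.
\end{proof}

Directly from the definition of $\cA$, if $e$ vanishes on $(-\infty,-C]$ then
\begin{equation}\label{decay}
|\cA e(v,-x)|\lesssim_C\|e\|_{L^\infty}\langle x\rangle^{-5}\qquad(-x\le v\le0).
\end{equation}

\section{Constructing the scalar nonlinearity}

We now prove Theorem \ref{main}(ii). Constants may depend on the objects in Proposition \ref{prof}, but not on $j$, $N_0$ or the parameters $\theta_j$ below. We write $o(1)$ for a quantity that tends to zero as $N_0\to\infty$, uniformly in the other variables.

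Let $N_0$ be large. Using the exponents of \cite{tao}, we set
\[
N_{j+1}:=N_j^{5/2},\qquad\Lambda_j:=N_j^{3/2},\qquad\ell_j:=\Lambda_j^{-1/8}=N_j^{-3/16},\qquad S_j:=N_j^{3/10}.
\]
For a sequence $\theta=(\theta_j)_{j\ge1}$ in the compact convex set $Q:=([-1,1]^{10})^{\mathbb N}$, define
\[
f(s):=\sum_{j\ge0}N_j^{-1/16}\,\psi_{\theta_{j+1}}(s-\Lambda_j).
\]
This is admissible, uniformly in $\theta$, and is supported within $O(1)$ of the numbers $\Lambda_j$.

By \eqref{decay} there is a constant $R$ such that $|V|\le1/2$ when $w\le-R$ and $v\le0$. At time $-R/N_0$ we take the data of $\Lambda_0V(N_0v,N_0w)$, smoothly cut off outside the ball of radius $R/N_0$. Suppose, for a contradiction, that for every $\theta\in Q$ the solution $u$ of \eqref{nlw} is smooth up to $t=0$. We work in the cone $v\le0$. By uniqueness, $u$ agrees with the free wave when $w\le-R/N_0$, and we use the free wave to extend $u$ to earlier times.

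The rescaled solution $U_j(v,w):=u(v/N_j,w/N_j)$ solves $\Box U_j=N_j^{-2}f(U_j)$. By \eqref{green}, for $-S_j<w<v\le0$ we have
\[
U_j=\Lambda_j\cA h_j+E_j,\qquad h_j:=\Lambda_j^{-1}\cH U_j(\cdot,-S_j),
\]
where
\begin{equation}\label{Ej}
|E_j|\lesssim N_j^{-2}\rho^{-5}\int_{-S_j}^w\int_w^v(\tau-w')^5|f(U_j)|\,d\tau\,dw'\lesssim N_j^{-1/5}\rho^{-4}.
\end{equation}

Let $J_\ell$ be the discrete version of $J$, built from the divided differences at the points $(0,-1-i\ell)$, $0\le i\le8$, and the difference quotient between $(0,-1)$ and $(-\ell,-1)$. Thus $J_\ell W=0$ exactly when $W$ vanishes at these ten points, and
\begin{equation}\label{Jl}
|J_\ell W-JW|\lesssim\ell\|W\|_{C^9},\qquad|J_\ell W|\lesssim\ell^{-8}\|W\|_{L^\infty},
\end{equation}
with norms taken near $(0,-1)$. Put
\[
D_j(\theta):=J_{\ell_j}(\Lambda_j^{-1}U_j-V).
\]
The map $\theta\mapsto f$ is continuous in the uniform norm. By the energy inequality and the radial Sobolev inequality, the values of $u$ off the axis depend continuously on $\theta$. Let $\pi$ be the nearest point projection onto $[-1,1]^{10}$. By the Schauder--Tychonoff theorem there is $\theta\in Q$ with
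\begin{equation}\label{fix}
\theta_j=\pi(\theta_j-D_j(\theta))\qquad\text{for all }j\ge1 .
\end{equation}
We fix this $\theta$.

\begin{proposition}\label{ind}
For every $j\ge0$:
\begin{enumerate}[(a)]
\item $\|h_j-g\|_{C^9([-2,0])}\le N_j^{-1/20}$;
\item $f(U_j)=0$ for $-\eps\le v\le0$, $-S_j\le w\le-2$;
\item $D_j=0$ if $j\ge1$, and $h_0=g$.
\end{enumerate}
\end{proposition}

By (c), $u(0,-1/N_j)=\Lambda_j\to\infty$. This contradicts the smoothness of $u$ at the origin, so Theorem \ref{main}(ii) follows from the proposition.

\begin{proof}
Since $S_0>R$, we have $h_0=g$. Then (b) holds for $j=0$ by \eqref{Ej} and Proposition \ref{prof}(ii).

Assume (a)--(c) for some $j$, and drop the index $j$ from $N,\Lambda,\ell,U,E$. Put $W:=\cA(h_j-g)$, so that $U=\Lambda(V+W)+E$. By (a), $\|W\|_{C^9}=o(1)$ on the triangle $-2\le w\le v\le0$. In the present coordinates the next scale is $1/\Lambda$. Set $\delta:=S_{j+1}/\Lambda=N^{-3/4}$. We first determine $f(U)$ on the rays $-\delta\le v\le0$.

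\emph{Step 1: near the vertex.} If $w\ge-\eps$, then by (b) only $w'\ge-2$ contributes to \eqref{Ej}. So $|E|\lesssim N^{-2}\rho^{-4}$, which is $O(N)=o(\Lambda)$ for $\rho\ge\delta/2$. Hence $\frac32\Lambda\le U\le3\Lambda$, and
\begin{equation}\label{vertex}
f(U)=0\qquad\text{for }w\ge-\eps,\ \rho\ge\delta/2 .
\end{equation}

\emph{Step 2: the rectangle $-\delta\le v\le0$, $-2\le w\le-\eps$.} Here we claim that
\begin{equation}\label{rect}
\begin{gathered}
U=\Lambda(V+W)+O(N^{-1/5}),\qquad U_v=\Lambda(V+W)_v+O(1),\\
\partial_v^iU=O(\Lambda^{i-1})\qquad(2\le i\le13).
\end{gathered}
\end{equation}
The first claim is \eqref{Ej}. By (a) and the identity $\cH\cA h_j=h_j$, the first thirteen $v$-derivatives of $V+W$ are $O(1)$. Now differentiate the integral in \eqref{green} $i$ times in $v$. The terms that remain double integrals are $O(N^{-1/5})$. By (b), the boundary terms are bounded by
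\[
N^{-2}\sum_{l<i}\int_{-2}^w|\partial_v^l[f(U)](v,w')|\,dw'.
\]
Induction on $i$ gives $\partial_v^iE=O(\Lambda^{i-1})$ for $1\le i\le13$, and \eqref{rect} follows.

On the rectangle $U\sim\Lambda$, so $f(U)=N^{-1/16}\psi_{\theta_{j+1}}(U-\Lambda)$. This vanishes unless $V+W=1+O(1/\Lambda)$, in which case $-w$ is within $o(1)$ of $x_0$ or of $1$. Accordingly we split $f(U)=F^{\rm cr}+F^{\rm pl}$ into a crossing part and a plateau part. Since $\Phi'(x_0)\ne0$, on each ray $F^{\rm cr}$ is supported in a set of measure $O(1/\Lambda)$. By \eqref{rect}, $\partial_v^iF^{\rm cr}=O(N^{-1/16}\Lambda^i)$ for $i\le13$.

\emph{Step 3: the plateau.} Write $v=\tau/\Lambda$ and $w=-1-\ell\xi$. By (c) and \eqref{Ej}, $\Lambda W=O(N^{-1/5})$ at the ten points defining $J_\ell$. Since $\Lambda\ell^8=1$ and $N^{-1/5}\le\ell$, the Lagrange interpolation formula gives
\[
\Lambda W(0,-1-\ell\xi)=O(\ell\langle\xi\rangle^9),\qquad W_v(0,-1)=O(\ell).
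\]
For $\ell\xi=o(1)$ we deduce that $U-\Lambda=(A+o(1))\tau-\xi^8+o(\langle\xi\rangle^8)$. As $A>0$ and $\tau\le0$, the support of $F^{\rm pl}$ lies in a region $|\tau|,|\xi|\lesssim1$. In such a region,
\[
U-\Lambda=A\tau-\xi^8+O(\ell),\qquad U_v=\Lambda(A+O(\ell)),\qquad\rho=1+O(\ell).
\]
With \eqref{rect} this gives, for $i\le13$,
\[
\Lambda^{-i}\partial_v^iF^{\rm pl}=N^{-1/16}\big(A^i\psi_{\theta_{j+1}}^{(i)}(A\tau-\xi^8)+O(\ell)\big).
\]
We have $N^{-2}N^{-1/16}\ell\Lambda^4=\Lambda_{j+1}$. Proposition \ref{prof}(iv) therefore yields
\begin{equation}\label{emit}
N^{-2}\int\cD F^{\rm pl}(\tau/\Lambda,w)\,dw=\Lambda_{j+1}\,(g_{\theta_{j+1}}+e)(\tau)\qquad(-S_{j+1}\le\tau\le0),
\end{equation}
where $\|e\|_{C^9}\lesssim\ell$, and $e$ vanishes for $\tau\le-C$.

\emph{Step 4: proof of (a) and (c) for $j+1$.} The operator $\cH$ commutes with dilations, so \eqref{cons} gives
\[
\Lambda_{j+1}h_{j+1}(\tau)=\Lambda h_j(\tau/\Lambda)+N^{-2}\int_{-S_j}^{-\delta}\cD[f(U)](\tau/\Lambda,w)\,dw .
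\]
For $\tau\in[-2,0]$, only $F^{\rm pl}$ and $F^{\rm cr}$ contribute to the integral, by (b) and \eqref{vertex}. In $C^9([-2,0])$ the first term is $O(\Lambda)$, and the contribution of $F^{\rm cr}$ is $O(\Lambda_{j+1}/(\ell\Lambda))$. Both are $O(\ell\Lambda_{j+1})$. Hence
\[
\|h_{j+1}-g_{\theta_{j+1}}\|_{C^9([-2,0])}\lesssim\ell .
\]
By \eqref{Ej} for $j+1$, \eqref{Jl} and Proposition \ref{prof}(iii), it follows that $D_{j+1}=\theta_{j+1}+O(\ell)$. So the projection in \eqref{fix} is inactive, $D_{j+1}=0$, and $\theta_{j+1}=O(\ell)$. Since $\ell=N_{j+1}^{-3/40}$, we also obtain (a).

\emph{Step 5: proof of (b) for $j+1$.} Let $(v,w)=(\tau/\Lambda,-x/\Lambda)$, with $-\eps\le\tau\le0$ and $2\le x\le S_{j+1}$. Then $\rho\sim x/\Lambda$. By (b) and \eqref{vertex}, the sources entering $E(v,w)$ are $F^{\rm pl}$, $F^{\rm cr}$, and those with $\rho\le\delta/2$. By \eqref{cons}, \eqref{emit} and \eqref{decay}, the first contributes
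\[
\Lambda_{j+1}\cA(g_{\theta_{j+1}}+e)(\tau,-x)=\Lambda_{j+1}\big(V(\tau,-x)+o(x^{-5})\big).
\]
By \eqref{Ej}, the other two contribute
\[
O\big(N^{-2}(\Lambda^{-1}+\delta^6)\rho^{-4}\big)=O(N^{5/2}x^{-4})=o(\Lambda+\Lambda_{j+1}x^{-5}),
\]
because $\Lambda^{1/5}(\Lambda_{j+1}x^{-5})^{4/5}=N^{33/10}x^{-4}$. Proposition \ref{prof}(ii) now gives $\frac32\Lambda_j\le U\le\frac12\Lambda_{j+1}$, and $f$ vanishes on this interval.
\end{proof}

\section{The sine-Gordon equation}

Fix a nonzero $g\in C_c^\infty((-1,1))$. We prove the following form of Theorem \ref{sg}: \emph{if $k$ is a large enough multiple of three, and $N_0$ is large enough depending on $k$, then the solution in dimension $2k+1$ with data $(g(N_0(|x|-1)),0)$ does not stay smooth on $[0,2]$.}

Suppose not. Then for arbitrarily large such $k$ there is a sequence $N_0\to\infty$ for which $u$ is smooth on $[0,2]$. Being even in time, it is smooth on $[-2,2]$. In this section, constants $C,c>0$ are independent of both $k$ and $N_0$. The notations $\lesssim$, $O$ and $o$ refer to the limit $N_0\to\infty$, and may depend on $k$.

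\subsection{Choosing a scale}
Let $h(t)$ be the value of $u$ on the axis. It is even, and vanishes for $|t|\le1/2$. Put $h^+:=h1_{t>0}$. Fix $\varphi\in C_c^\infty((0,1))$ with integral one and with vanishing first and second moments, and let $\varphi_\delta:=\delta^{-1}\varphi(\cdot/\delta)$.

The free wave with radial data $(a,b)$ equals $\partial_tTa+Tb$ on the axis, where
\[
T=\frac1{(2k-1)!!}(t^{-1}\partial_t)^{k-1}t^{2k-1}=\sum_{i<k}\beta_it^{i+1}\partial_t^i,\qquad\beta_{k-1}\ne0;
\]
see \cite[\S2.4]{evans}. After integration by parts, the Duhamel term therefore contributes $O(\delta^{1-k})$ to $h^+*\varphi_\delta$. The data contribute $O(\delta^{-k})$. For $\delta=1/N_0$ and $t=1+y/N_0$, they contribute $\beta_{k-1}N_0^k(g^{(k)}*\varphi)(y)+O(N_0^{k-1})$. Thus
\[
X:=\sup_{t\le2,\ 0<\delta\le1}(2-t)^k\delta^2|h^+*\varphi_\delta(t)|\gtrsim N_0^{k-2}.
\]
Since $h^+$ is smooth, the supremum is attained at some $(t_0,1/N)$ with $1/2\le t_0<2$. Put
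\[
\Lambda:=|h^+*\varphi_{1/N}(t_0)|,\qquad Y:=\Lambda N^{-2}=(2-t_0)^{-k}X .
\]
Then
\begin{equation}\label{sizes}
Y\gtrsim N_0^{k-2},\qquad N^2\lesssim\Lambda\lesssim N^k,\qquad N(2-t_0)\to\infty,
\end{equation}
where the last claim follows from $X\lesssim(2-t_0)^kN^{k-2}$.

Let $t_1:=t_0+(2-t_0)/k$. By maximality, $|h^+*\varphi_\delta(t)|\le4Y\delta^{-2}$ for $t\le t_1$ and $\delta\le1$. With $\delta_l:=2^{-l}\delta$, we have
\[
h^+=h^+*\varphi_\delta*\varphi_\delta+\sum_{l\ge0}h^+*(\varphi_{\delta_{l+1}}+\varphi_{\delta_l})*(\varphi_{\delta_{l+1}}-\varphi_{\delta_l}),
\]
and the last factor has vanishing moments of orders $0,1,2$. Using also that $h$ is even, we conclude that for $\gamma\in W^{3,1}(\R)$ supported in $[-t_1,t_1]$,
\begin{equation}\label{test}
\Big|\int h\gamma\Big|\le CY\big(\delta^{-2}\|\gamma\|_{L^1}+\delta\|\gamma'''\|_{L^1}\big)\qquad(0<\delta\le1).
\end{equation}

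\subsection{Derivative bounds}
Put $s:=r/\sqrt k$. Then $\cA h$ is the convolution of $h$ with $s^{-1}G_k(\cdot/s)$, where $G_k$ is the probability density proportional to $(1-\tau^2/k)_+^{k-1}$. As $k\to\infty$, $G_k$ and its first six derivatives converge in $L^1(\langle\tau\rangle^3d\tau)$ to $\pi^{-1/2}e^{-\tau^2}$ and its derivatives. So \eqref{test} with $\delta=s$ gives
\begin{equation}\label{heatb}
|\partial_t^i\partial_s^l\cA h|\le CYs^{-2-i-l}\qquad(i+l\le3)
\end{equation}
on the triangle $-t_1\le w<v\le t_1$.

\begin{lemma}\label{high}
Let $M:=Y\rho^{-3}$. For $1/4\le v\le t_1$ and $-v\le w<v$, we have $|u|\lesssim\rho M$, $|u_v|\lesssim M$, and $|\partial_v^iu|\lesssim\rho^{-1}M^{i-1}$ for all $i\ge2$.
\end{lemma}

\begin{proof}
The first two bounds follow from \eqref{heatb} and Lemma \ref{rad}(iii). Note that $\rho M\gtrsim1$. Equation \eqref{null} can be written
\[
\partial_w\partial_v(\rho^ku)=-k(k-1)\rho^{k-2}u-\tfrac14\rho^k\sin u .
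\]
If the bounds hold for orders below $i$, then
\[
|\partial_w\partial_v^i(\rho^ku)|\lesssim\rho^{k-2}M^{i-1}=Y^{i-1}\rho^{k+1-3i}.
\]
The exponent of $\rho$ is not $-1$, since $3$ divides $k$. If it exceeds $-1$, then $i<k$, and we integrate from the axis, where $\partial_v^i(\rho^ku)$ vanishes. Otherwise we integrate from the initial point $w=-v$, where $\partial_v^i(\rho^ku)=O(N_0^i)=O(Y^{i-1})$. In both cases $|\partial_v^i(\rho^ku)|\lesssim\rho^{k-1}M^{i-1}$, and the product rule closes the induction.
\end{proof}

Now move the point $t=t_0$ of the axis to the origin, dilate spacetime by $N$, and keep the names of the variables. Divide $h$ by $\Lambda$, and put $U:=\cA h$. Then
\begin{equation}\label{resc}
\Box u=N^{-2}\sin u,\qquad u=\Lambda U+E,\qquad|E_v|,|E_w|\le N^{-2}\rho,\qquad|E|\le N^{-2}\rho^2 .
\end{equation}
The bounds \eqref{test} and \eqref{heatb} hold with $Y=1$, the former for $\delta\le N$. By \eqref{sizes}, they hold on regions that exhaust the whole space. Lemma \ref{high} holds with $M=\Lambda\rho^{-3}$, and $|h*\varphi(0)|=1$.

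Along a subsequence of $N_0$, $h$ converges to a distribution $\bar h_k$ which obeys \eqref{test} with $Y=1$ for all $\gamma$ and $\delta$, and which has $|\bar h_k*\varphi(0)|=1$. By \eqref{heatb}, $U\to\bar U:=\cA\bar h_k$ in $C^2_{\rm loc}$ off the axis.

\subsection{A dominant resonance}

\begin{lemma}\label{res}
For some arbitrarily large $k$, and after possibly replacing $u$ by $-u$, there is a point $p=(v_0,v_0-\rho_0)$ with the following properties. Here $c_0>0$ is independent of $k$.
\begin{enumerate}[(i)]
\item $\bar U_w(p)=0$. The number $\bar\xi:=\bar U_v(p)$ lies in $[ck^{-1/2},Ck^{-1/2}]$, and $\rho_0$ lies in $[c\sqrt k,C\sqrt k]$.
\item On the segment $v=v_0$, $|\rho-\rho_0|\le c_0$, the functions $\bar U_{vv},\bar U_{vw},\bar U_{ww}$ lie in $[c,C]$ and differ by at most $Ck^{-1/2}$.
\item No other point with $v=v_0$ and $\rho\ge\rho_0-c_0$ has both $\bar U_w=0$ and $|\bar U_v|=\bar\xi$.
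\end{enumerate}
\end{lemma}

\begin{proof}
Along a subsequence of $k$, $\bar h_k$ converges weakly in the dual of $W^{3,1}$ to a nonzero limit. As a function of $(t,s)$, $\bar U$ then converges in $C^2_{\rm loc}$ to the heat flow $W$ of this limit at time $\sigma=s^2/4$. In particular $W\not\equiv0$, $|W|\le Cs^{-2}$ and $W_s=\frac s2W_{tt}$.

Choose $s$ with $W(\cdot,s)\not\equiv0$. This function is not monotone. Indeed, otherwise its limits at $\pm\infty$ would be preserved by the flow, so they would both vanish. Hence the analytic function $W_t(\cdot,s)$ has a zero $t'$ of finite order $n$. We use Sturm's classical observation: by Taylor expansion, $\eta^{-n}W_t$, evaluated at $t=t'+\eta y$ and heat time $\sigma-\eta^2$, converges in $C^1_{\rm loc}$ as $\eta\to0$ to a nonzero multiple of $e^{-\partial_y^2}y^n$. This is a Hermite polynomial, with $n$ simple real zeros. So there is a point $(t_*,s_*)$ with $W_t=0$ and $W_{tt}\ne0$, and hence $W_s\ne0$.

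For large $k$, the function $2\bar U_w=\bar U_t-k^{-1/2}\bar U_s$ therefore vanishes at some $(t,s_*)$ with $t$ close to $t_*$. At this point $\bar U_v=\bar U_r=k^{-1/2}\bar U_s$, so $\bar\xi:=|\bar U_v|$ has the size claimed in (i). On the ray through this point, any point with $\bar U_w=0$ and $|\bar U_v|=\bar\xi$ has $s\le C$, because $|\bar U_r|\le Ck^{-1/2}s^{-3}$. Let $p$ be the one with the largest radius, and change sign so that $\bar U_v(p)>0$. This gives (i).

For $s\ge s_*/2$, the derivatives $\partial_v\bar U_r=\bar U_{vv}-\bar U_{vw}$ and $\partial_w\bar U_r=\bar U_{vw}-\bar U_{ww}$ are at most $Ck^{-1/2}$ in size. So for small $c_0$ we have $\bar\xi/2\le\bar U_r\le2\bar\xi$ on the segment. Since $\bar U_{vw}=(k/\rho)\bar U_r$ by \eqref{null}, we obtain (ii). In particular $\bar U_w$ has only one zero on the segment, and (iii) follows from the choice of $p$.
\end{proof}

\subsection{The next wave}
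Fix $k$ as in the lemma. By (ii), for large $N_0$ there is $w_0=v_0-\rho_0+o(1)$ with $U_w(v_0,w_0)=0$. Put $\xi:=U_v(v_0,w_0)=\bar\xi+o(1)$. Fix a smooth $\chi\ge0$ supported in $[-1,1]$ with integral one, and define the wave packet
\[
\gamma(v):=\Lambda^{1/2}\chi(y)e^{-i\Lambda\xi(v-v_0)},\qquad y:=\Lambda^{1/2}(v-v_0).
\]
By \eqref{test} with $\delta=1/\Lambda$, we have $\int u(v,v)\gamma(v)\,dv=O(\Lambda^3)$.

We now compute the same integral from \eqref{cons}, starting from the line $w_1=-Nt_0$, which was $w=0$ before rescaling. By Lemma \ref{high}, $\partial_v^n\cH u(v,w_1)=O(Y^k(Y/N)^n)$, where $Y=\Lambda N^{-2}$ is the original value. Repeated integration by parts and \eqref{sizes} show that this term contributes $O(1)$. In the other term we move the derivatives in $\cD$ onto $\gamma$. We conclude that
\[
I:=(-i\Lambda\xi)^{1-k}\iint_{w_1<w<v}\rho^{2k}\partial_v^{k-1}(\rho^{-k}\gamma)\,\sin u\,dv\,dw
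\]
is $O(N^2\Lambda^{4-k})=O(\Lambda^{5-k})$. We will reach a contradiction by showing that $|I|\gtrsim\Lambda^{-1/2}$.

Put $\varrho:=v_0-w$. The region $\varrho\le\Lambda^{-1/20}$ contributes $O(\Lambda^{-(k+1)/20})=O(\Lambda^{-1})$. The rest of $I$ equals $(I_+-I_-)/2i$, where
\[
I_\pm:=\iint\varrho^k\,a(y,w)\,e^{\pm iu-i\Lambda\xi(v-v_0)}\,dy\,dw .
\]
The amplitude $a$ is supported in $|y|\le1$. Uniformly in $w$, it equals $\chi(y)+o(1)$ in every $C^n_y$, and $a_w=o(1)$.

\emph{Large radii.} Choose $R=R(k)>\rho_0+c_0$ so that $|u_v|\le\Lambda\xi/2$ for $\varrho\ge R$. In this range, $n$ integrations by parts in $v$ bound the $y$-integral by a sum of terms
\[
\varrho^k\Lambda^{-l_0/2}\prod_{j\ge1}\Lambda^{-l_j-1}\sup_{|y|\le1}|\partial_v^{l_j+1}u|,\qquad\sum_{j\ge0}l_j=n,\quad l_j\ge1\ (j\ge1).
\]
By Lemma \ref{high} and $\varrho\lesssim N\lesssim\Lambda^{1/2}$, each term is $O(\Lambda^{-1}\varrho^{k+2-n})$. With $n=k+4$, this range contributes $O(\Lambda^{-1})$.

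For $\varrho\le R$ we use \eqref{resc} to replace $u$ by $\Lambda U(v,w)+E(v_0,w)$, at a cost of $O(N^{-2}\Lambda^{-1/2})$. We absorb $e^{\pm iE(v_0,w)}$ into $a$, which keeps the properties listed above. By \eqref{heatb}, the second derivatives of $U$ in $(v,w)$ are bounded by $B:=C(1+(\varrho/\sqrt k)^{-4})$, and $\Lambda^{-1/2}B=o(1)$. From now on, derivatives of $U$ are evaluated on the ray $v=v_0$. We use two estimates.
\begin{itemize}
\item If $|U_w|\gtrsim1$ on an interval $\cI$, then one integration by parts in $w$ shows that $\cI$ contributes $O(\Lambda^{-1}\sup_\cI\varrho^{k-1}B)$.
\item For every $w$, two integrations by parts in $y$ bound the $y$-integral by
\begin{equation}\label{yint}
C\varrho^kB^2\,(1+\Lambda|{\pm}U_v-\xi|^2)^{-1}.
\end{equation}
\end{itemize}

\emph{Intermediate radii.} By Lemma \ref{res}(iii) and compactness, the range $\rho_0-c_0\le\varrho\le R$ for $I_-$, and the range $\rho_0+c_0\le\varrho\le R$ for $I_+$, split into finitely many intervals on each of which $U_w$ or $\pm U_v-\xi$ is bounded away from zero. These ranges contribute $O(\Lambda^{-1})$.

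\emph{The main term.} Consider $I_+$ on $|\varrho-\rho_0|\le c_0$, and write $w=w_0+\Lambda^{-1/2}z$. By Lemma \ref{res}(ii), \eqref{yint} is $O(\langle z\rangle^{-2})$. By dominated convergence, the modulus of this contribution, multiplied by $\Lambda^{1/2}\rho_0^{-k}$, tends to
\begin{multline*}
\Big|\iint\chi(y)e^{\frac i2(\bar U_{vv}y^2+2\bar U_{vw}yz+\bar U_{ww}z^2)}\,dy\,dz\Big|\\
=\Big(\frac{2\pi}{\bar U_{ww}}\Big)^{1/2}\Big|\int\chi(y)e^{\frac i2(\bar U_{vv}-\bar U_{vw}^2/\bar U_{ww})y^2}\,dy\Big|,
\end{multline*}
with derivatives taken at $p$. By Lemma \ref{res}(ii), the last phase is at most $Ck^{-1/2}$, so the limit is at least $c$.

\emph{Small radii.} Divide $\Lambda^{-1/20}\le\varrho\le\rho_0-c_0$ into intervals $\cI$ with $c\xi\le|\cI|\sup_\cI B\le\xi/8$. On each of them, either $|U_w|\ge\xi/8$ throughout, or $|U_w|\le\xi/4$ throughout. The intervals of the first kind contribute a total of
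\[
O\Big(\Lambda^{-1}\sum_\cI|\cI|\sup_\cI\varrho^{k-1}B^2\Big)=O(\Lambda^{-1}).
\]
On an interval of the second kind, wherever $\pm U_v\ge\xi/2$ we have by \eqref{null}
\[
\pm U_{vw}=\pm\frac k\varrho(U_v-U_w)\ge\frac{k\xi}{4\varrho}\ge c .
\]
So $\{\pm U_v\ge\xi/2\}$ is a subinterval, on which $\pm U_v$ increases at rate at least $c$. Integrating \eqref{yint}, we see that for large $N_0$ the interval $\cI$ contributes at most
\[
C\Lambda^{-1/2}\sup_\cI\varrho^kB^2\le C\Lambda^{-1/2}\xi^{-1}|\cI|\sup_\cI\varrho^kB^3 .
\]
The function $\varrho^kB^3$ is increasing, and $B\le C$ at $\rho_0-c_0$. By Lemma \ref{res}(i), these intervals contribute at most
\[
C\Lambda^{-1/2}\xi^{-1}\rho_0(\rho_0-c_0)^k\le Cke^{-c\sqrt k}\rho_0^k\Lambda^{-1/2}.
\]

Altogether $|I|\ge(c-Cke^{-c\sqrt k}-o(1))\rho_0^k\Lambda^{-1/2}$. For large $k$ this is the desired contradiction, and Theorem \ref{sg} is proved.

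\section{Global regularity in ten dimensions}

We now prove Theorem \ref{main}(i). Let $u$ be a smooth solution on $[0,T_*)\times\R^{10}$, with $T_*<\infty$, supported in a fixed ball. We must show that $u$ is bounded. Constants may depend on $u$, $f$, $T_*$ and the exponents used, but not on the dyadic frequencies $K,N\ge1$. Unmarked Lebesgue norms are taken over $[0,T_*)\times\R^{10}$.

Let $P_N$ be inhomogeneous Littlewood--Paley projections in space, let $u_N:=P_Nu$, and let $\tilde P_N$ be slightly wider projections with $\tilde P_NP_N=P_N$. For large $N$ put
\[
S_NF(t):=\int_0^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}\,N\tilde P_NF(t')\,dt' .
\]
Then $Nu_N=-S_NP_Nf(u)$, up to a free wave that decays rapidly in $N$ in all the norms below. Set
\[
q:=\frac{220}{81},\qquad\beta:=\frac{11q}{20}=\frac{121}{81}.
\]
H\"older's inequality gives $\|F\|_{L^q}\le\|F\|_{L^{22/9}}^{9/10}\|F\|_{L^\infty}^{1/10}$.

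\begin{lemma}\label{lin}
For all $F$,
\begin{equation}\label{str}
\|S_NF\|_{L^\infty_tL^2_x}+N^{-19/20}\|S_NF\|_{L^q}+N^{-5}\|S_NF\|_{L^\infty}\lesssim\|F\|_{L^2}.
\end{equation}
If $K\le N$ and $|F|\le1_\Omega$, where each time slice of $\Omega$ is a union of dyadic cubes of side $1/K$, then
\begin{equation}\label{amal}
\|S_NF\|_{L^\infty}\lesssim N^{\frac92}K^{\frac{11}{20}}|\Omega|^{\frac{11}{20}},\qquad
\|S_NF\|_{L^q}\lesssim N^{\frac9{10}}K^{\frac1{10}}|\Omega|^{\frac{11}{20}}\log N .
\end{equation}
\end{lemma}

\begin{proof}
We use Strichartz's estimate \cite{strichartz}, which on $\R^{1+10}$ states that $\|e^{it|\nabla|}\phi\|_{L^{22/9}}\lesssim\|\phi\|_{\dot H^{1/2}}$. Together with the inequalities of Minkowski, Bernstein and H\"older, it gives \eqref{str}.

Split $S_N=\sum_TS_{N,T}$ according to $t-t'\sim T$. Here $T$ takes $O(\log N)$ dyadic values with $1/N\le T\lesssim1$, and the first piece covers $t-t'\le1/N$. On a time interval of length $T$, the function $S_{N,T}F$ depends only on $F$ in an interval of length $O(T)$. Apply Strichartz and Cauchy--Schwarz on each such interval, and sum using $\ell^2\subset\ell^{22/9}$. This gives
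\begin{equation}\label{near}
\|S_{N,T}F\|_{L^{22/9}}\lesssim N^{1/2}T^{1/2}|\Omega|^{1/2}.
\end{equation}

By stationary phase, the kernel of $S_N$ at time separation $\tau$ is
\[
O\big(N^{10}(1+N\tau)^{-9/2}(1+N||x|-\tau|)^{-20}\big).
\]
For $\tau$ in the piece $T$, the spatial $L^1$ norm of the kernel is $O((NT)^{9/2})$. For $L\ge1$, a cube $Q$ of side $1/K$ meets the $L/N$-neighbourhood of a sphere in measure $O(LK|Q|/N)$. So the $L^1$ norm of the kernel on $Q$ is $O(N^{9/2}T^{-9/2}K|Q|)$. Therefore
\begin{equation}\label{far}
\|S_{N,T}F\|_{L^\infty}\lesssim N^{9/2}\min\big(T^{11/2},\,T^{-9/2}K|\Omega|\big).
\end{equation}
Summing in $T$ gives the first bound in \eqref{amal}. If we combine \eqref{near} with the second term of \eqref{far} by H\"older's inequality, the powers of $T$ cancel. Summing in $T$ then gives the second bound.
\end{proof}

We track the three bounds
\begin{equation}\label{three}
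N\|u_N\|_{L^\infty_tL^2_x}\lesssim N^{-s},\qquad N\|u_N\|_{L^q}\lesssim N^{-a},\qquad N\|u_N\|_{L^\infty}\lesssim N^\lambda .
\end{equation}
The energy inequality gives $u\in L^\infty_tH^1_x$, and hence $f(u)\in L^\infty_tH^1_x$. So by \eqref{str}, these bounds hold with $(s,a,\lambda)=(1,0,4)$. The splitting at frequency $N^{1-\eps}$ in the next lemma follows \cite[Appendix A]{tao}.

\begin{lemma}\label{dec}
Suppose that \eqref{three} holds with $0\le s\le5$, $a\ge0$ and $\lambda\ge1$. Let $0<\eps<1$ and $M:=N^{1-\eps}$. Then
\[
P_Nf(u)=\sum_{M^{1/\lambda}\lesssim K\le M}F_K+R,\qquad\|R\|_{L^2}\lesssim M^{-s-1}.
\]
Here $|F_K|\lesssim1_{\Omega_K}$, where $\Omega_K$ is a set as in Lemma \ref{lin} with $|\Omega_K|\lesssim(K^aM)^{-q}$.
\end{lemma}

\begin{proof}
Let $u^\flat:=\sum_{K\le M}u_K$, and let $\zeta\in C_c^\infty(\R^{10})$ equal $1$ on the support of $u$. Since $f$ is Lipschitz, $\|f(u)-\zeta f(u^\flat)\|_{L^2}\lesssim M^{-s-1}$. It remains to decompose the bounded function $P_N(\zeta f(u^\flat))$.

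Let $u_K^*$ be the spatial convolution of $|u_K|$ with $K^{10}(1+K|x|)^{-20}$. It is comparable to a constant on each cube of side $1/K$. Since $u_K=\tilde P_Ku_K$, we have
\[
|\nabla^iu_K(t,y)|\lesssim K^i(1+K|x-y|)^{20}u_K^*(t,x).
\]
At each time, let $\Omega_K$ be the union of the dyadic cubes of side $1/K$ on which $Ku_K^*\ge M$ somewhere. By \eqref{three} and the inequalities of Young and Chebyshev, $|\Omega_K|\lesssim(K^aM)^{-q}$, and $\Omega_K$ is empty unless $K^\lambda\gtrsim M$. Let $F_K$ be the restriction of $P_N(\zeta f(u^\flat))$ to $\Omega_K\setminus\bigcup_{K'<K}\Omega_{K'}$.

If $(t,x)$ lies in none of the sets $\Omega_K$ with $K\le M$, then
\[
|\nabla^iu^\flat(t,y)|\lesssim M^i(\log N)(1+N|x-y|)^{20}\qquad(i\ge1).
\]
By the chain rule, $|\nabla^n(\zeta f(u^\flat))(t,y)|\lesssim(M\log N)^n(1+N|x-y|)^{20n}$. Integrate by parts $n$ times against the kernel of $P_N$, with $n$ large depending on $\eps$. This gives $|P_N(\zeta f(u^\flat))(t,x)|\lesssim N^{-10}(1+|x|)^{-20}$, which can be included in $R$.
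\end{proof}

From now on, let $s$ be the supremum of the exponents at most $5$ for which the first bound in \eqref{three} holds. Let $a$ be the supremum of the exponents at most $2$ for the second bound, and let $\lambda$ be the infimum of the exponents for the third. If $\lambda<1$, then $\sum_N\|u_N\|_{L^\infty}<\infty$, and we are done. So suppose that $1\le\lambda\le4$.

We apply Lemmas \ref{lin} and \ref{dec} with nearly optimal exponents, and let $\eps\to0$. Write $K=N^y$, so that in the limit $1/\lambda\le y\le1$. The first term of \eqref{str} gives $s\ge\min(5,s+1,\frac q2(1+\frac a\lambda))$. Since $0\le a/\lambda\le2$, it follows that
\begin{equation}\label{sbound}
s\ge\frac q2\Big(1+\frac a\lambda\Big)\ge1+\frac{\beta a}\lambda .
\end{equation}
Using \eqref{str} for $R$ and \eqref{amal} for the $F_K$, we also obtain
\begin{align*}
\lambda&\le\max\Big(4-s,\ \ \tfrac92-\beta+\max_y\,(\tfrac{11}{20}-\beta a)y\Big),\\
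a&\ge\min\Big(2,\ \ s+\tfrac1{20},\ \ \beta-\tfrac9{10}+\min_y\,(\beta a-\tfrac1{10})y\Big).
\end{align*}
By \eqref{sbound} and $\beta<3/2$, comparison with $y=1/\lambda$ shows that the entries containing $s$ can be deleted. The second inequality then gives $a\ge\beta-1$, so $\beta a>\frac{11}{20}$. Both extrema are therefore attained at $y=1/\lambda$.

The first inequality now reads
\begin{equation}\label{one}
\beta a\le\tfrac{11}{20}+(\tfrac92-\beta)\lambda-\lambda^2 .
\end{equation}
The right side is less than $2.9<2\beta$, so $a<2$. The second inequality thus reads
\begin{equation}\label{two}
a(\lambda-\beta)\ge(\beta-\tfrac9{10})\lambda-\tfrac1{10}>0 .
\end{equation}
In particular $\lambda>\beta$. Multiplying \eqref{one} by $\lambda-\beta$ and inserting \eqref{two}, we arrive at
\[
0\ge\lambda^3-\frac92\lambda^2+\frac{869}{180}\lambda+\frac{121}{180}
=\Big(\lambda-\frac{23}{10}\Big)^2\Big(\lambda+\frac1{10}\Big)+\frac{1289-20\lambda}{9000}.
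\]
The right side is positive for $1\le\lambda\le4$. This contradiction completes the proof of Theorem \ref{main}.

\end{document}
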